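\documentclass[11pt, letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\artanh}{artanh}

\title{Tight Bounds for Online Vertex Cover with Vertex Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The primal dual algorithms for online matching with general vertex arrival, due to Wang and Wong (ICALP 2015) and Tang and Zhang (EC 2024), solve two online problems at once: they build a $0.526$-competitive fractional matching and a $1.901$-competitive fractional vertex cover. The first ratio was recently shown to be optimal. The optimal ratio for vertex cover has remained open.

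In this paper, we determine it for both fractional and integral algorithms. For fractional algorithms, the optimal ratio is exactly $\beta^* = 1+\frac e2\sqrt{k^2-1}\approx 1.9008$, where $k\tanh k=1$. The same ratio is optimal for randomized integral algorithms on bipartite graphs, provided that every vertex announces its side. Without the announcement, the optimal integral ratio is exactly $2$. This last bound holds even on bipartite graphs, and even in the fully online model, where decisions can wait until deadlines. All bounds are unconditional, and no proof needs computer assistance.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Online matching and online vertex cover are dual problems, and most algorithms for one of them also solve the other. In the one-sided model of Karp, Vazirani, and Vazirani~\cite{KVV}, both are well understood. The optimal ratio is $1-1/e$ for matching. It is $e/(e-1)$ for vertex cover~\cite{WW}, which contains the ski rental problem~\cite{KMMO} as a special case.

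Two models remove the assumption that one side of the graph is known in advance. Tang and Zhang~\cite{TZ24} studied both for matching. Their algorithms maintain nondecreasing dual variables, and after scaling these variables form an online fractional vertex cover. We ask how good such a cover can be, and whether it can be rounded online.

\paragraph{General Vertex Arrival.}
In the model of Wang and Wong~\cite{WW}, all vertices arrive one by one, each with its edges to the earlier vertices. A vertex cover algorithm must keep all revealed edges covered, and may never take a vertex out of its cover.

\paragraph{Fully Online Model.}
In the model of Huang et al.~\cite{HKT}, every vertex also has a deadline, which comes after the arrivals of all its neighbors. The decision on a vertex can be postponed until its deadline. This can only help the algorithm.

\paragraph{Previous Results.}
Taking both endpoints of a greedy matching is $2$-competitive for vertex cover in both models. For general vertex arrival, Wang and Wong~\cite{WW} gave a $\beta^*$-competitive fractional algorithm, where $\beta^*\approx1.901$, and rounded it without loss on bipartite graphs with known sides. They also proved a lower bound of $1.753$. Lu~\cite{Lu} recently improved the lower bound, but to our knowledge a gap to $\beta^*$ remained. We are not aware of any stronger unconditional lower bound for integral algorithms.

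The algorithm of Wang and Wong also builds a fractional matching with ratio $1/\beta^*\approx0.526$. Tang and Zhang~\cite{TZ24} recovered this ratio by a pricing algorithm and proved a hardness of $0.584$. Tang~\cite{Tang} then showed that $1/\beta^*$ is optimal for matching. This does not settle vertex cover, because a cover can be small without being accompanied by a large matching that is built online.

In the fully online model, the dual variables of the algorithms in~\cite{TZ24, HTWZ} give a fractional cover with ratio below $1.67$.

\subsection{Our Contributions}

We determine the optimal competitive ratio of online vertex cover with general vertex arrival in each of the following settings.

\begin{center}
\begin{tabular}{llcl}
\hline
Algorithm & Graphs & Optimal ratio & Hardness\\
\hline
fractional & general or bipartite & $\beta^*$ & Theorem~\ref{thm:fractional}\\
randomized integral & bipartite, sides announced & $\beta^*$ & Theorem~\ref{thm:fractional}\\
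randomized integral & general, or bipartite with sides hidden & $2$ & Theorem~\ref{thm:integral}\\
\hline
\end{tabular}
\end{center}

The algorithms are the known ones, and our contribution is the two matching hardness results. Together with~\cite{Tang}, the first shows that the optimal fractional ratios of matching and vertex cover are exact reciprocals. The second also holds in the fully online model. Hence, in both models, fractional covers beat the greedy algorithm but no online rounding of them does, unless the sides are announced.

We do not resolve the corresponding rounding question for matching, namely whether an integral algorithm attains $1/\beta^*$. The optimal ratio of fractional vertex cover in the fully online model also remains open.

\paragraph{Prices as Probabilities.}
As in the lower bound of Wang and Wong, our first instance is a bipartite graph in which each new vertex is adjacent to all earlier vertices of the other side. The difficulty is to decide when the arrivals should switch sides, and how many vertices to send. We let a random walk decide. The walk has a \emph{level} $w\in[0,1]$. The level rises while one side keeps receiving new neighbors, and it is reflected to $1-w$ when the sides switch. The instance ends when the level reaches $1$, and the offline solution buys the side that is receiving neighbors at that moment.

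Tang and Zhang~\cite{TZ24} interpret the dual variables economically: a vertex posts a price $g$, which is its share of the gain from an edge. We use the price function of the optimal algorithm as a \emph{posterior probability}. At level $w$, the side that is receiving neighbors is the one bought offline with probability exactly $g(w)$. The sizes of the arriving groups then make the algorithm indifferent between covering new vertices and covering old ones, at every step. As a result, a short charging argument bounds the cost of all online algorithms, and the ratio reduces to one integral.

\paragraph{Hiding the Sides.}
Our second instance is bipartite, but its bipartition is fixed only at the end. Groups of vertices are repeatedly merged with random relative orientations, so the vertices that the algorithm leaves uncovered end up spread evenly over both sides. We nest $H$ time scales of equal total size. The offline solution leaves out half of every scale, while an online algorithm can leave out only a constant number of scales in total.

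\subsection{Other Related Works}

Under edge arrivals, the greedy algorithm is optimal even fractionally. This was shown by Gamlath et al.~\cite{GKMSW} for matching and by Tang and Zhang~\cite{TZ26} for vertex cover. Gamlath et al.\ also gave a $(1/2+\Omega(1))$-competitive integral matching algorithm for general vertex arrival. Demange and Paschos~\cite{DP} studied earlier variants of online vertex cover.

Both of our proofs follow Yao's principle~\cite{Yao}. Posterior probabilities of the offline solution were recently used to design online algorithms by Kesselheim et al.~\cite{KMPS}; we use them to design an adversary. Merging components whose relative orientation is unknown is a classical idea in lower bounds for online coloring~\cite{GL}. The odd maps between label sets in Section~\ref{sec:integral} resemble the projections used in hardness of approximation. There, Khot and Regev~\cite{KR} ruled out ratios below $2$ for polynomial-time algorithms on general graphs, assuming the Unique Games Conjecture. Our bound makes no assumption on running time.

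\section{Preliminaries}
\label{sec:prelim}

\paragraph{General Vertex Arrival.}
The vertices of a graph $G=(V,E)$ arrive one at a time, and each reveals its edges to the earlier vertices. A fractional algorithm maintains values $y_v\in[0,1]$ subject to two rules:
\begin{itemize}
    \item after each arrival, $y_u+y_v\ge1$ for every revealed edge $(u,v)$;
    \item no value ever decreases.
\end{itemize}
Its cost $\ALG$ is the final value of $\sum_v y_v$. An integral algorithm uses only the values $0$ and $1$. We say that the \emph{sides are announced} if $G$ is bipartite with sides $L$ and $R$, and every vertex reveals its side on arrival.

\paragraph{Fully Online Model.}
Each event is the arrival or the deadline of a vertex, and all neighbors of $v$ arrive before the deadline of $v$. The algorithm must fix $y_v$ by the deadline of $v$, and the final values must cover all edges.

An algorithm for general vertex arrival also works in this model, at no larger cost: fix each $y_v$ at the value it has at the deadline of $v$. The result is feasible because every edge is covered when its later endpoint arrives, which is before both deadlines.

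\paragraph{Competitive Ratio.}
Let $\OPT$ be the size of a minimum vertex cover. An algorithm is \emph{$c$-competitive} if there is a constant $C$ such that $\E[\ALG]\le c\cdot\OPT+C$ on every fixed instance. Replacing every $y_v$ by its expectation turns a randomized algorithm, integral or not, into a deterministic fractional algorithm with the same expected cost.

\paragraph{The Price Function.}
For $k>1$ and $w\in[0,1]$, define
\[
f(w)=\Big(\frac{k+1}2-w\Big)^{\frac{k+1}{2k}}\Big(\frac{k-1}2+w\Big)^{\frac{k-1}{2k}},
\qquad
g(w)=\frac{f(w)}{f(w)+1-w},
\qquad
\mu(w)=\frac{\partial f(w)}{\partial k}.
\]
The function $f$ is due to Wang and Wong~\cite{WW}. All three functions are smooth in $(k,w)$, and a prime denotes the derivative in $w$. Let $k^*\approx1.19968$ be the unique solution of $\artanh(1/k)=k$, or equivalently of $k\tanh k=1$. Let
\[
\beta^*=1+f(0)\big|_{k=k^*}=1+\frac e2\sqrt{(k^*)^2-1}\approx1.90076 .
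\]
The next lemma collects all the calculus that we need. It is proved in Appendix~\ref{app:calculus}.

\begin{lemma}
\label{lem:calculus}
For every $k>1$ and $w\in[0,1]$, the following hold.
\begin{enumerate}
    \item $f(w)>0$ and $f'(w)=-w/f(1-w)$.
    \item $g(w)>0$, $g'(w)>0$, $g(1)=1$, $g(w)+g(1-w)>1$, and
    \begin{equation}
    \label{eq:g}
    \frac{g'(w)}{g(w)}\cdot\frac{g(1-w)}{g(w)+g(1-w)-1}=\frac1{f(w)} .
    \end{equation}
    \item $\mu'(w)=w\,\mu(1-w)/f(1-w)^2$. If $k>k^*$, then $\mu(w)>0$.
    \item The quantity $\displaystyle \rho(k)=\frac1{\mu(1)}\int_0^1\frac{\mu'(w)}{g(w)}\,dw$ tends to $\beta^*$ as $k$ decreases to $k^*$.
\end{enumerate}
\end{lemma}

\section{Fractional Algorithm for General Vertex Arrival}
\label{sec:algorithm}

For completeness, we recall the algorithm of Wang and Wong with a short analysis. Nothing in this section is new. Fix $k=k^*$.

\paragraph{The Algorithm.}
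When $v$ arrives with neighbors $N(v)$, let $\theta$ be the largest number in $[0,1]$ with
\[
\sum_{u\in N(v)}\max\{\theta-y_u,\,0\}\le f(\theta).
\]
Raise every $y_u$ with $u\in N(v)$ to at least $\theta$, and set $y_v=1-\theta$.

\begin{theorem}[Wang and Wong~\cite{WW}]
\label{thm:ww}
The algorithm is $\beta^*$-competitive on general graphs. If the sides are announced, there is a $\beta^*$-competitive randomized integral algorithm.
\end{theorem}

\begin{proof}
Let $\Phi(y)=y+f(1-y)$. By Lemma~\ref{lem:calculus}, $\Phi'=1/g$ is positive and decreasing, and $\Phi(1)=\beta^*$. Fix a minimum vertex cover $C^*$ of the final graph. It suffices to maintain
\[
\sum_u y_u\le\sum_{u\in C^*}\Phi(y_u),
\]
where both sums range over the vertices that have arrived.

When $v$ arrives, let $\Delta\le f(\theta)$ be the total increase of its neighbors. The left side grows by $\Delta+1-\theta$. If $v\in C^*$, the right side grows by at least $\Phi(1-\theta)=1-\theta+f(\theta)$. Otherwise $N(v)\subseteq C^*$, and the right side grows by at least
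\[
\frac{\Delta}{g(\theta)}=\Delta+\frac{\Delta(1-\theta)}{f(\theta)}=\Delta+1-\theta,
\]
where the last equality holds because either $\theta=1$ or $\Delta=f(\theta)$.

To round, draw one uniform $\tau\in[0,1]$ at the start. Take $u\in L$ as soon as $y_u\ge\tau$, and take $v\in R$ as soon as $y_v>1-\tau$. This covers every edge, and takes every vertex $v$ with probability $y_v$.
\end{proof}

\section{Tight Hardness for General Vertex Arrival}
\label{sec:fractional}

In this section, we show that Theorem~\ref{thm:ww} cannot be improved.

\begin{theorem}
\label{thm:fractional}
For $c<\beta^*$, no algorithm is $c$-competitive for online vertex cover with general vertex arrival. This holds for fractional and for randomized algorithms, even on bipartite graphs whose sides are announced.
\end{theorem}

We first build a random instance with weighted vertices, which we call \emph{blocks}. At the end of the section, we replace each block by a set of unweighted vertices.

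\paragraph{Hard Instance.}
Fix $k>k^*$ and a positive integer $n$, and write $g_j=g(j/n)$ for $0\le j\le n$. For a side $S\in\{L,R\}$, let $\bar S$ be the other side.

The instance is driven by a Markov chain, which we call the \emph{walk}. Its states are pairs $(S,j)$ of a side and a \emph{level} $j\in\{0,\dots,n\}$. Let $(S_t,j_t)$ be the state at step $t=1,2,\dots$, starting from $(S_1,j_1)=(L,0)$.
\begin{itemize}
    \item From $(S,j)$ with $j<n$, the walk \emph{advances} to $(S,j+1)$ with probability
    \[
    p_j=\frac{g_j+g_{n-j}-1}{g_{j+1}+g_{n-j}-1},
    \]
    and otherwise \emph{switches} to $(\bar S,n-j)$.
    \item At $(S,n)$ the walk stops. We call $S$ the \emph{winner} and denote it by $W$.
\end{itemize}
By Lemma~\ref{lem:calculus}, $0<p_j<1$. Hence the walk stops with probability one.

The graph starts with a block $B_0$ of weight $m_0=1$ on side $L$. At every step $t$, including the last one, a block $B_t$ arrives on side $\bar S_t$. It is adjacent to all earlier blocks of side $S_t$. It remains to define its weight $m_t$.

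The \emph{entry level} of $B_t$ is $n-j_t$, and the entry level of $B_0$ is $0$. Consider a block $B_s$ on side $S$, and a level $j$ that is at least its entry level. If the walk visits $(S,j)$ after step $s$, we say that the first such step \emph{charges} $B_s$ at level $j$. In particular, if step $t$ charges $B_s$, then $B_t$ is adjacent to $B_s$. Let $M_t$ be the total weight of the blocks charged by step $t$. We set
\begin{equation}
\label{eq:weights}
m_t=\frac{\ell_{j_t}}{\sigma_{j_t}}\cdot M_t,
\qquad\text{where}\qquad
\sigma_j=1-\frac{1-g_j}{g_{n-j}},
\qquad
\ell_j=\begin{cases}1-g_j/g_{j+1} & \text{if } j<n,\\ 1 & \text{if } j=n.\end{cases}
\end{equation}
The numbers $\sigma_j$ and $\ell_j$ are positive by Lemma~\ref{lem:calculus}. Both $M_t$ and $m_t$ are determined by the first $t$ steps of the walk.

\paragraph{Properties of the Walk.}
The next lemma explains the two quantities in~\eqref{eq:weights}.

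\begin{lemma}
\label{lem:walk}
Condition on the first $t$ steps, and let $(S_t,j_t)=(S,i)$.
\begin{enumerate}
    \item The winner is $S$ with probability $g_i$.
    \item For $j\ge n-i$, the block $B_t$ is charged at level $j$ with probability $(1-g_i)/g_j$. It is never charged with probability $\sigma_i$.
    \item If step $t$ charges a block, then it is the last step to do so with probability $\ell_i$.
\end{enumerate}
Moreover, $B_0$ is charged at level $j$ with probability $g_0/g_j$.
\end{lemma}

\begin{proof}
The choice of $p_j$ gives
\[
g_j=p_j\,g_{j+1}+(1-p_j)(1-g_{n-j}).
\]
So the process that equals $g_{j_t}$ when $S_t=S$, and $1-g_{j_t}$ otherwise, is a bounded martingale. Since $g_n=1$, its final value is the indicator of $W=S$. This proves the first claim.

Fix a side $X$, and assign \emph{height} $h$ to the two states $(X,h)$ and $(\bar X,n-h)$. A switch preserves the height, and an advance on side $\bar X$ lowers it. Thus the only way to pass from height at most $j$ to a larger height is to advance from $(X,j)$.

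Suppose that the current state has height at most $j$ and is not $(X,j)$. Then $X$ can win only if the walk later visits $(X,j)$. By the first claim and the Markov property,
\begin{equation}
\label{eq:visit}
\Pr[\text{the walk later visits }(X,j)]=\Pr[W=X]\,/\,g_j ,
\end{equation}
where both probabilities are conditioned on the current state. The same observation shows that a block is charged at consecutive levels in increasing order, starting from its entry level.

For the second claim, apply~\eqref{eq:visit} with $X=\bar S$, for which the current height is $n-i$. The block $B_t$ is never charged exactly when it is not charged at level $n-i$.

The third claim is trivial for $i=n$. For $i<n$, the block is charged again exactly when the walk later visits $(S,i+1)$. By~\eqref{eq:visit}, this has probability $g_i/g_{i+1}$.

Finally, $B_0$ is charged at level $0$ by step $1$. For $j\ge1$, apply~\eqref{eq:visit} at step $1$ with $X=L$.
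\end{proof}

\paragraph{Competitive Ratio.}
We compare two random variables. Let $m(W)$ be the total weight of the winning side, and let $m(\mathrm{ch})$ be the total weight of the blocks that are charged at least once. The winning side is a vertex cover, so the offline cost is at most $m(W)$. We first estimate both expectations, and then show that no online algorithm pays less than $\E[m(\mathrm{ch})]$.

\begin{lemma}
\label{lem:mass}
Fix $k>k^*$. For all sufficiently large $n$, the expected total weight of all blocks is finite, and
\[
\lim_{n\to\infty}\frac{\E[m(\mathrm{ch})]-1}{\E[m(W)]}=\rho(k).
\]
\end{lemma}

\begin{proof}
Define
\[
\nu_j=g_j\cdot\E\Big[\sum_{t:\,j_t=j}M_t\Big]\quad(0\le j\le n),
\qquad
\kappa_i=\frac{\ell_i}{\sigma_i}\cdot\frac{1-g_i}{g_i}\quad(0\le i<n).
\]
By~\eqref{eq:weights}, the blocks that arrive at steps of level $i$ have expected total weight $\ell_i\nu_i/(\sigma_ig_i)$. By Lemma~\ref{lem:walk}, each of them lies on the winning side with conditional probability $1-g_i$, and is charged at level $j\ge n-i$ with conditional probability $(1-g_i)/g_j$. The block that arrives at level $n$ is never charged and does not lie on the winning side. Adding the contribution of $B_0$, we obtain
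\begin{align}
\nu_j&=g_0+\sum_{i=n-j}^{n-1}\kappa_i\nu_i\qquad(0\le j\le n), \label{eq:system}\\
\E[m(W)]&=g_0+\sum_{i=0}^{n-1}\kappa_i\nu_i=\nu_n,
\qquad
\E[m(\mathrm{ch})]=1+\sum_{i=0}^{n-1}\frac{\kappa_i\nu_i}{g_{n-i}} . \label{eq:expectations}
\end{align}
So far, these are identities in $[0,\infty]$. Write~\eqref{eq:system} as $\nu=g_0\ind+K\nu$, where $K$ is a nonnegative matrix and $\ind$ is the all-ones vector.

\emph{An approximate solution.} In the following, the constants in $O(\cdot)$ depend only on $k$. Let $w_i=i/n$. By~\eqref{eq:g} and the smoothness of $g$, we have $\ell_i/\sigma_i=1/(nf(w_i))+O(n^{-2})$ for $i<n$. Since $(1-g(w))/g(w)=(1-w)/f(w)$, this gives
\[
\kappa_i=\frac{1-w_i}{n\,f(w_i)^2}+O(n^{-2}).
\]
Let $\vec\mu$ be the vector with entries $\mu(w_j)$, which are positive because $k>k^*$. By Lemma~\ref{lem:calculus}(3) and the substitution $w=1-u$,
\[
(K\vec\mu)_j=\int_{1-w_j}^1\frac{(1-u)\,\mu(u)}{f(u)^2}\,du+O(1/n)
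=\int_0^{w_j}\mu'(w)\,dw+O(1/n)
=\mu(w_j)-\mu(0)+O(1/n).
\]
As $\mu(0)>0$, there is $\varepsilon=O(1/n)$ such that
\begin{equation}
\label{eq:sandwich}
(1-\varepsilon)\,\mu(0)\,\ind\;\le\;\vec\mu-K\vec\mu\;\le\;(1+\varepsilon)\,\mu(0)\,\ind .
\end{equation}
For large $n$ we have $\varepsilon<1$. Then $K\vec\mu\le\delta\vec\mu$ for some $\delta<1$, so the series $\sum_{r\ge0}K^r$ converges to the nonnegative matrix $(I-K)^{-1}$.

\emph{Finiteness.} Define $\nu^{(T)}$ in the same way as $\nu$, counting only the steps $t\le T$. These steps charge only $B_0$ and blocks that arrive by step $T-1$. Hence $\nu^{(0)}=0$ and $\nu^{(T)}\le g_0\ind+K\nu^{(T-1)}$. It follows that $\nu^{(T)}\le g_0(I-K)^{-1}\ind$ for all $T$. By monotone convergence, $\nu$ is finite, and so is the expected total weight.

\emph{The limit.} Now~\eqref{eq:system} gives $\nu=g_0(I-K)^{-1}\ind$. Multiplying~\eqref{eq:sandwich} by $(I-K)^{-1}$, we get
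\[
\nu_j=\big(1+O(1/n)\big)\cdot\frac{g_0}{\mu(0)}\cdot\mu(w_j)\qquad\text{for all } j .
\]
Substitute this into~\eqref{eq:expectations}. The ratio in the statement tends to
\[
\frac1{\mu(1)}\int_0^1\frac{(1-u)\,\mu(u)}{f(u)^2\,g(1-u)}\,du
=\frac1{\mu(1)}\int_0^1\frac{\mu'(w)}{g(w)}\,dw=\rho(k). \qedhere
\]
\end{proof}

A fractional algorithm on the weighted instance maintains a nondecreasing value $y_s\in[0,1]$ for every block, covers all revealed edges, and finally pays $\sum_sm_sy_s$. We allow it to observe the walk up to the current step.

\begin{lemma}
\label{lem:online}
If the expected total weight is finite, then every fractional algorithm pays at least $\E[m(\mathrm{ch})]$ in expectation.
\end{lemma}

\begin{proof}
Let $z_s(t)$ be the value of $1-y_s$ after step $t$. It is determined by the first $t$ steps and is nonincreasing in $t$. Let $Z$ be the final value of $\sum_sm_s(1-y_s)$, that is, the weight that the algorithm saves.

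We bound the saving on each block by its value at the last step that charges it, or at its arrival if it is never charged. Since $B_0$ is always charged,
\[
Z\le\sum_{t\ge1}\Big(m_t\,z_t(t)\cdot\ind[B_t\text{ is never charged}]
+\sum_{s:\,t\text{ charges }B_s}m_s\,z_s(t)\cdot\ind[t\text{ is the last step to charge }B_s]\Big).
\]
In the $t$-th term, everything except the two indicators is determined by the first $t$ steps. By Lemma~\ref{lem:walk}, the conditional expectations of the indicators are $\sigma_{j_t}$ and $\ell_{j_t}$.

If step $t$ charges $B_s$, then the edge between $B_s$ and $B_t$ is covered after step $t$, so $z_s(t)\le1-z_t(t)$. Therefore
\[
\E[Z]\le\E\Big[\sum_{t\ge1}\Big(\sigma_{j_t}m_t\,z_t(t)+\ell_{j_t}M_t\,\big(1-z_t(t)\big)\Big)\Big]
=\E\Big[\sum_{t\ge1}\sigma_{j_t}m_t\Big].
\]
The equality holds because $\ell_{j_t}M_t=\sigma_{j_t}m_t$ by~\eqref{eq:weights}, so the choices of the algorithm cancel. By Lemma~\ref{lem:walk}, the right side is the expected weight of the blocks that are never charged. Subtracting both sides from the expected total weight proves the lemma.
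\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fractional}]
Suppose that an algorithm $\mathcal A$ satisfies $\E[\ALG]\le c\cdot\OPT+C$ with $c<\beta^*$. We may assume that $\mathcal A$ is deterministic and fractional. By Lemma~\ref{lem:calculus}(4), we can fix $k>k^*$ with $\rho(k)>c$. By Lemma~\ref{lem:mass}, we can then fix $n$ such that the expected total weight is finite and
\begin{equation}
\label{eq:gap}
\E[m(\mathrm{ch})]>c\cdot\E[m(W)].
\end{equation}

For positive integers $T$ and $N$, we turn $\mathcal A$ into an algorithm for the weighted instance. For each $t\le T$, present the block $B_t$ to $\mathcal A$ as $\lceil Nm_t\rceil$ vertices that arrive one by one, joining adjacent blocks by complete bipartite graphs. After each step, set $y_s$ to the average value of the vertices of $B_s$. Averaging the edge constraints shows that these values are feasible, and they never decrease. If the walk lasts for more than $T$ steps, set all values to $1$ from step $T+1$ on.

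If the walk stops within $T$ steps, the unweighted graph has $\OPT\le N\,m(W)+T+1$, and the weighted algorithm pays at most $\ALG/N$. Otherwise, it pays the total weight. Hence Lemma~\ref{lem:online} gives
\[
\E[m(\mathrm{ch})]\le c\cdot\E[m(W)]+\frac{c(T+1)+C}{N}
+\E\Big[\ind[\text{the walk has more than }T\text{ steps}]\cdot\sum_sm_s\Big].
\]
Let $N\to\infty$, and then let $T\to\infty$. The last term vanishes by dominated convergence, which contradicts~\eqref{eq:gap}.
\end{proof}

\section{Tight Hardness for Integral Algorithms}
\label{sec:integral}

The rounding in Theorem~\ref{thm:ww} uses the sides of the vertices. In this section, we show that without them no integral algorithm improves on the greedy algorithm.

\begin{theorem}
\label{thm:integral}
For $c<2$, no randomized integral algorithm is $c$-competitive for online vertex cover in the fully online model, and hence none is with general vertex arrival. This holds even on bipartite graphs, if the sides are not announced.
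\end{theorem}

\paragraph{Hard Instance.}
Fix an integer $H\ge4$. Take the complete rooted tree with depths $0,\dots,H-1$ in which every internal node has $H^2$ children. Number its nodes $1,\dots,T$ in the order in which a depth-first search enters them. Let $D=8H^4T^2$.
\begin{itemize}
    \item \emph{Labels.} Node $t$ has the label set $V_t=\{\pm1,\dots,\pm D^{T-t}\}$. In particular, $V_T=\{\pm1\}$.
    \item \emph{Maps.} For each $t\ge2$, we independently draw a random odd map $\pi_t:V_{t-1}\to V_t$. The values $\pi_t(x)$ for $x>0$ are independent and uniform, and $\pi_t(-x)=-\pi_t(x)$. For $s\le t$, let $\pi_{s,t}=\pi_t\circ\dots\circ\pi_{s+1}$, which maps $V_s$ to $V_t$ and is the identity if $s=t$.
    \item \emph{Vertices.} A node at depth $d$ has $N/H^{2d}$ vertices, divided equally among its labels. Here $N$ is any integer for which all these numbers are integral. Each depth has $N$ vertices in total.
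    \item \emph{Edges.} Let $s$ be a proper ancestor of $t$. A vertex of $s$ with label $x$ is adjacent to a vertex of $t$ with label $y$ if and only if $\pi_{s,t}(x)=-y$.
    \item \emph{Timing.} The vertices of $t$ arrive when the search enters $t$, and reach their deadlines when the search leaves $t$.
\end{itemize}
All neighbors of a vertex belong to ancestors or descendants of its node, so they arrive before its deadline. What the algorithm sees before the search enters $t$ depends only on $\pi_2,\dots,\pi_{t-1}$.

\paragraph{Competitive Ratio.}
Give a vertex of node $t$ with label $x$ the sign $\pi_{t,T}(x)\in\{\pm1\}$. Since the maps are odd, every edge joins vertices of opposite signs, and exactly half of the vertices of each node are positive. Thus the graph is bipartite and $\OPT\le HN/2$.

Fix a deterministic integral algorithm. Let $u_t$ be the fraction of the vertices of $t$ that it leaves out of the cover. Define $U_t=u_t$ for a leaf. For an internal node, define $U_t=u_t+\bar U_t$, where $\bar U_t$ is the average of $U_{t'}$ over the children $t'$ of $t$. In other words, $U_t$ sums, over all depths, the average of $u$ over the nodes of that depth in the subtree of $t$. In particular $U_t\le H$, and $\ALG=(H-U_1)N$.

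Consider an internal node $s$ with children $t_1<\dots<t_{H^2}$. Let $A_j\subseteq V_s$ be the set of labels whose vertices have no left-out neighbor in the subtrees of $t_1,\dots,t_j$, and let $a_j=|A_j|/|V_s|$. Thus $a_0=1$. Since the output is a vertex cover, $u_s\le a_{H^2}$.

For a node $t$ in the subtree of $t_j$, we measure how evenly $A_{j-1}$ is spread over the labels of $t$:
\[
P_{s,t}(y)=\frac{|A_{j-1}\cap\pi_{s,t}^{-1}(y)|}{|V_s|},
\qquad
\varepsilon_{s,t}=\sum_{y\in V_t}\Big|P_{s,t}(y)-\frac{a_{j-1}}{|V_t|}\Big| .
\]

\begin{lemma}
\label{lem:spread}
For every node $t$ and every proper ancestor $s$ of $t$, we have $\E[\varepsilon_{s,t}]\le\sqrt{2/D}$.
\end{lemma}

\begin{proof}
Condition on $\pi_2,\dots,\pi_{t-1}$. This determines $A_{j-1}$, because the deadlines in the subtrees of $t_1,\dots,t_{j-1}$ pass before the search enters $t$. For $x\in V_{t-1}$, let $q(x)=|A_{j-1}\cap\pi_{s,t-1}^{-1}(x)|/|V_s|$. Then
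\[
P_{s,t}(y)=\sum_{x>0}\Big(q(x)\cdot\ind[\pi_t(x)=y]+q(-x)\cdot\ind[\pi_t(x)=-y]\Big).
\]
The terms are independent, and the term for $x$ has second moment $(q(x)^2+q(-x)^2)/|V_t|$. So $P_{s,t}(y)$ has mean $a_{j-1}/|V_t|$ and variance at most $\|q\|_2^2/|V_t|$. Hence the conditional expectation of $\varepsilon_{s,t}$ is at most $\sqrt{|V_t|\cdot\|q\|_2^2}$.

Next, $\|q\|_2^2$ is at most the probability that two independent uniform labels of $V_s$ have the same image under $\pi_{s,t-1}$. The two labels are equal with probability $1/|V_s|$, and each map $\pi_r$ merges two distinct labels with probability at most $1/|V_r|$. Therefore
\[
\E\big[\|q\|_2^2\big]\le\sum_{r=s}^{t-1}\frac1{|V_r|}\le\frac2{|V_{t-1}|}=\frac{2}{D\,|V_t|}.
\]
The lemma follows from Jensen's inequality.
\end{proof}

Let $\mathcal E$ be the sum of all $\varepsilon_{s,t}$. There are at most $HT$ such pairs, so by the choice of $D$,
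\begin{equation}
\label{eq:error}
\E[\mathcal E]\le HT\sqrt{2/D}=\frac1{2H}.
\end{equation}
The next lemma says that leaving out many vertices below a node forces the algorithm to take almost all vertices of the node itself.

\begin{lemma}
\label{lem:scales}
For every internal node $s$, we have $u_s\le e^{-H\bar U_s}+\mathcal E$.
\end{lemma}

\begin{proof}
Fix a child $t_j$ of $s$. As $U_{t_j}$ is a sum of at most $H$ averages, some node $t$ in the subtree of $t_j$ has $u_t\ge U_{t_j}/H$. Let $Y\subseteq V_t$ be the set of labels that have a left-out vertex of $t$, so that $|Y|\ge u_t|V_t|$. A label $x\in A_{j-1}$ with $-\pi_{s,t}(x)\in Y$ does not belong to $A_j$. Hence
\[
a_j\le a_{j-1}-\sum_{y\in Y}P_{s,t}(-y)
\le a_{j-1}(1-u_t)+\varepsilon_{s,t}
\le a_{j-1}\,e^{-U_{t_j}/H}+\varepsilon_{s,t}.
\]
Apply this for $j=1,\dots,H^2$. The nodes $t$ are distinct for different $j$, and $\sum_jU_{t_j}=H^2\bar U_s$. We conclude that $u_s\le a_{H^2}\le e^{-H\bar U_s}+\mathcal E$.
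\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
We claim that every node $s$ at height $h$ in the tree satisfies
\[
U_s\le2+h\,(e^{-H}+\mathcal E).
\]
This is clear for a leaf. Let $s$ be an internal node. If $\bar U_s\le1$, then $U_s\le2$. Otherwise, Lemma~\ref{lem:scales} gives $U_s\le\bar U_s+e^{-H}+\mathcal E$, and the claim follows by induction.

Applying the claim to the root and using~\eqref{eq:error}, we get $\E[U_1]\le2+He^{-H}+\frac12\le3$. So every deterministic algorithm has
\[
\E[\ALG]\ge(H-3)N,\qquad\text{while}\qquad\OPT\le HN/2 .
\]
The same bound holds for a randomized algorithm, by averaging over its random bits. Letting $N\to\infty$ shows that every $c$-competitive algorithm has $c\ge2-6/H$. Since $H$ is arbitrary, $c\ge2$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:calculus}}
\label{app:calculus}

For a function $\phi$ on $[0,1]$, write $\bar\phi(w)=\phi(1-w)$. Let
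\[
a=\frac{k+1}2,\qquad b=\frac{k-1}2,\qquad Q=ab=\frac{k^2-1}4,\qquad P(w)=(a-w)(b+w)=Q+w(1-w).
\]
Then $a+b=k$, $a-b=1$, $\ln(a/b)=2\artanh(1/k)$, and $\bar P=P$.

\paragraph{Part 1.}
We have $f=(a-w)^{a/k}(b+w)^{b/k}>0$ and $\bar f=(b+w)^{a/k}(a-w)^{b/k}$. Therefore
\begin{equation}
\label{eq:f}
f\bar f=P,\qquad(\ln f)'=-\frac{a}{k(a-w)}+\frac{b}{k(b+w)}=-\frac wP .
\end{equation}
This gives $f'=-wf/P=-w/\bar f$. We also record that
\[
f(0)=\sqrt{ab}\cdot(a/b)^{1/(2k)}=\tfrac12\sqrt{k^2-1}\cdot e^{\artanh(1/k)/k},
\]
which yields the closed form of $\beta^*$ at $k=k^*$.

\paragraph{Part 2.}
Let $d=f+1-w$, so that $g=f/d>0$ and $g(1)=1$. By~\eqref{eq:f},
\[
g'=\frac{(1-w)f'+f}{d^2}=\frac{f\bar f-w(1-w)}{\bar f\,d^2}=\frac{Q}{\bar f\,d^2},
\qquad
g+\bar g-1=\frac{f\bar f-w(1-w)}{d\,\bar d}=\frac{Q}{d\,\bar d}.
\]
Both are positive, and
\[
\frac{g'}{g}\cdot\frac{\bar g}{g+\bar g-1}
=\frac{Q}{\bar f\,d^2}\cdot\frac df\cdot\frac{\bar f}{\bar d}\cdot\frac{d\,\bar d}{Q}=\frac1f .
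\]

\paragraph{Part 3.}
Differentiating $f'=-w/\bar f$ in $k$ gives $\mu'=w\bar\mu/\bar f^{\,2}$. Let $\lambda=\mu/f=\partial_k\ln f$. Since $\partial_kP=k/2$, differentiating the two identities~\eqref{eq:f} and the formula for $\ln f(0)$ in $k$ gives
\begin{equation}
\label{eq:lambda}
\lambda+\bar\lambda=\frac{k}{2P},\qquad\lambda'=\frac{kw}{2P^2},\qquad\lambda(0)=\frac{k-\artanh(1/k)}{k^2}.
\end{equation}
The function $k-\artanh(1/k)$ is increasing on $(1,\infty)$ and vanishes at $k^*$. So for $k>k^*$ we have $\lambda(w)\ge\lambda(0)>0$, and hence $\mu(w)>0$.

\paragraph{Part 4.}
Since $1/g=1+(1-w)/f$, we have
\[
\int_0^1\frac{\mu'}{g}\,dw=\mu(1)-\mu(0)+J,
\qquad\text{where}\qquad
J=\int_0^1\frac{(1-w)\,\mu'}{f}\,dw=\int_0^1\frac{w(1-w)\,\bar\lambda}{P}\,dw .
\]
The factor $w(1-w)/P$ is invariant under $w\mapsto1-w$. We may therefore replace $\bar\lambda$ by $(\lambda+\bar\lambda)/2=k/(4P)$, which gives
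\[
J=\frac k4\int_0^1\frac{P-Q}{P^2}\,dw .
\]
By partial fractions, $\frac k4\int_0^1P^{-1}\,dw=\frac12\ln(a/b)=\artanh(1/k)$. By~\eqref{eq:lambda} and the same symmetry,
\[
\frac k4\int_0^1\frac{dw}{P^2}=\int_0^1\frac{kw}{2P^2}\,dw=\lambda(1)-\lambda(0)=\frac{k}{2Q}-2\lambda(0).
\]
Hence $J=\artanh(1/k)-k/2+2Q\lambda(0)$.

All these quantities are continuous in $k$. At $k=k^*$, we have $\lambda(0)=0$ and $\artanh(1/k)=k$. So $\mu(0)=0$ and $J=k/2$. Using $f(0)f(1)=Q$, we also get
\[
\mu(1)=f(1)\cdot\frac{k}{2Q}=\frac{k}{2f(0)} .
\]
Therefore $\rho(k)$ tends to $1+J/\mu(1)=1+f(0)=\beta^*$. \qed

\end{document}
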